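\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ind}{\boldsymbol{1}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title[Exact asymptotics of the critical curve]{Polymer pinning at an interface:\\ exact asymptotics of the critical curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a simple random walk that pays $2h$ for each step below an interface and collects $\beta(1+s\zeta_i)$ if it touches the interface at time $i$, the $\zeta_i$ being i.i.d.\ and centered. P\'etr\'elis bounded the critical curve $h_c^s(\beta)$ of this model from below. For the underlying pinning problem, Berger and Lacoin found the leading order of the logarithm of the gap between the quenched and annealed critical points.

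We determine the gap itself up to a factor $1+o(1)$, uniformly along the critical curve, as $\beta s\to0$. The formula is explicit except for one constant $\cc\in(0,0.097)$, which does not depend on the law of the disorder. For the pure pinning model the gap is equivalent to a universal multiple of $\exp(-\pi/(2\sigma^2))$, where $\sigma^2$ is the variance of the normalized weight of a contact. The same constant $\cc$ governs every marginally relevant renewal pinning model. The proof relies on an exact description of the critical curve, valid at any disorder strength: the polymer is delocalized if and only if the moment of order $2/3$ of its pinned partition function never exceeds one.
\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{The model}
Let $(S_n)_{n\ge0}$ be the simple symmetric random walk on $\mathbb Z$ started at $0$, with law $P$. Put $\Delta_i=1$ if $S_{i-1}+S_i<0$, and $\Delta_i=0$ otherwise. The disorder $(\zeta_i)_{i\ge0}$, with law $\PP$, is an i.i.d.\ sequence of centered, non-constant variables with all exponential moments finite. We write
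\[
\lambda(t)=\log\E\big(e^{t\zeta_1}\big),\qquad
\sigma^2(t)=\Var\big(e^{t\zeta_1-\lambda(t)}\big)=e^{\lambda(2t)-2\lambda(t)}-1 .
\]
For $\beta,s,h\ge0$, the hamiltonian of P\'etr\'elis \cite{Pet} is, up to an additive constant,
\[
H_{n}=\beta\sum_{i=1}^n(1+s\zeta_i)\ind_{\{S_i=0\}}-2h\sum_{i=1}^n\Delta_i .
\]
The first term favors contacts with the interface. The second one, together with entropy, pushes the walk into the upper half plane.

\subsection{Previous results and physical motivations}
The model describes a hydrophobic chain near an oil--water interface that carries attractive impurities. The case $h=0$ is the pure pinning model, and the limit $h=\infty$ is the wetting model. Alexander and Sidoravicius \cite{AS} showed that disorder strictly enlarges the localized phase of a pinning model. The main theorem of \cite{Pet} quantifies this: for small $s$, disorder raises the critical curve at least as much as an extra reward $c\beta^2s^2$ per contact.

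The annealed bound corresponds to an extra reward $\lambda(\beta s)$. Whether it is attained at weak disorder was disputed in the physics literature \cite{FLNO,DHV}. Alexander \cite{Al} and Toninelli \cite{T1} proved that the gap between the quenched and annealed critical points is smaller than any power of the disorder strength. Giacomin, Lacoin and Toninelli \cite{GLT1,GLT2} proved that it is positive. The best estimate known to us is that of Berger and Lacoin \cite{BL}. For pure pinning with disorder $s\zeta_i$ and $\Var(\zeta_1)=1$, it says that the gap is
\begin{equation}\label{BL}
\exp\Big(-(1+o(1))\frac{\pi}{2s^2}\Big).
\end{equation}
Their result covers renewal processes, and therefore each fixed $h$. It does not give the order of magnitude of the gap, because of the $o(1)$ in the exponent.

When the return probabilities decay like $n^{-1-a}$ with $a>1$ or $a\in(1/2,1)$, an equivalent of the gap was found in \cite{BCPSZ} and \cite{CTT} respectively. The random walk belongs to the marginal case $a=1/2$. There, Wei and Yu \cite{WY} constructed a scaling limit of the partition functions at the annealed critical point, following the construction of the critical stochastic heat flow by Caravenna, Sun and Zygouras \cite{CSZ}. A closely related marginal model is the directed polymer in dimension $1+2$. Its free energy is known up to multiplicative constants, by Berger, Caravenna and Turchi \cite{BCT} and Berger and Nakajima \cite{BN}, and the existence of an exact prefactor is Conjecture~1 of \cite{BN}. We prove the counterpart of that conjecture for the critical point of the pinning model.

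\subsection{The free energy}
Let $Z^{\rm pin}_{2n}=E\big(e^{H_{2n}}\ind_{\{S_{2n}=0\}}\big)$. The limit
\[
\Phi^s(\beta,h)=\lim_{n\to\infty}\frac1{2n}\log Z^{\rm pin}_{2n}
\]
exists almost surely. It is non-random and non-negative, and it does not change if the constraint $S_{2n}=0$ is dropped (see \cite[Chapter 4]{G}). The polymer is localized when $\Phi^s(\beta,h)>0$ and delocalized otherwise.

\subsection{The critical curve}
There is $h_c^s(\beta)\in[0,\infty]$ such that localization holds exactly for $h<h_c^s(\beta)$. For $h\in[0,\infty]$ put $r_h=\sqrt{1-e^{-4h}}$. Without disorder, localization is equivalent to $e^\beta(1-r_h/2)>1$ (see \cite{Pet}). Thus
\[
h_c^0(\beta)=-\tfrac14\log\big(1-4(1-e^{-\beta})^2\big)\quad\text{for }0\le\beta<\log2,
\]
and $h_c^0(\beta)=\infty$ for $\beta\ge\log2$. The annealed curve is
\[
h_a=h_c^0(\beta_a),\qquad\text{where }\beta_a=\beta+\lambda(\beta s).
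\]
In this notation, the bounds of \cite{Pet} read $h_c^0(\beta+c\beta^2s^2)\le h_c^s(\beta)\le h_a$. Our first result locates the quenched curve for all values of the parameters.

\begin{theorem}\label{th:moment}
For all $\beta,s,h\ge0$,
\[
\Phi^s(\beta,h)=0\quad\Longleftrightarrow\quad \E\big[(Z^{\rm pin}_{2n})^{2/3}\big]\le1\ \text{ for every }n\ge1 .
\]
\end{theorem}

\begin{rem}
A different characterization of the critical point, of variational type, is due to Cheliotis and den Hollander \cite{CdH}. By the reverse Minkowski inequality, Theorem~\ref{th:moment} contains the rare stretch bound $h_c^s(\beta)\ge h_c^0\big(\beta+\frac32\lambda(\frac23\beta s)\big)$; see \cite{BG,T2} for bounds of this kind.
\end{rem}

\subsection{The disordered model}
For $h\in(0,\infty]$, define numbers $p_h(n)$ and $\mathsf k(h)$ by
\begin{gather}
\sum_{n\ge0}p_h(n)z^n=\frac{2-r_h}{\sqrt{1-z}+\sqrt{1-e^{-4h}z}-r_h},\label{ph}\\
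\mathsf k(h)=\lim_{N\to\infty}\Big(\frac{\pi}{(2-r_h)^2}\sum_{n=1}^Np_h(n)^2-\log N\Big).\notag
\end{gather}
The limit exists by Appendix~\ref{app:h}. For $t>0$ set
\[
\mathsf d(h,t)=\frac{\sqrt\pi}{2-r_h}\,\exp\Big(\frac{\mathsf k(h)}2-\frac{\pi}{2(2-r_h)^2\sigma^2(t)}\Big).
\]
We denote Euler's constant by $\gamma_E$. The following is our main result.

\begin{theorem}\label{th:main}
There is a constant $\cc$, independent of the law of $\zeta_1$, with
\begin{equation}\label{cbound}
0<\cc\le\frac{e^{-\pi/4-\gamma_E/2}}{2\sqrt\pi}<0.097,
\end{equation}
such that the following holds. For every $\eps\in(0,\cc)$ there is $t_0>0$, depending only on $\eps$ and on the law of $\zeta_1$, such that whenever $0<\beta s\le t_0$,
\[
h_c^0\big(\beta_a-(\cc+\eps)\,\mathsf d(h_a,\beta s)\big)\ \le\ h_c^s(\beta)\ \le\ h_c^0\big(\beta_a-(\cc-\eps)\,\mathsf d(h_a,\beta s)\big).
\]
\end{theorem}

\begin{rem}
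Only the product $\beta s$ has to be small, so both ends of the curve are covered. If $s\to0$ with $\beta\in(0,\log2)$ fixed, or if $\beta\to0$ with $s>0$ fixed, then $2-r_{h_a}=2e^{-\beta_a}$ and the theorem gives
\[
h_a-h_c^s(\beta)\sim\cc\,\frac{\sqrt\pi}{2}\,(h_c^0)'(\beta)\,e^{\beta+\mathsf k(h_a)/2}\exp\Big(-\frac{\pi e^{2\beta_a}}{8\sigma^2(\beta s)}\Big).
\]
\end{rem}

\begin{rem}
Formula \eqref{defc} below characterizes $\cc$ through a scaling limit of the model. We do not obtain a closed expression for it.
\end{rem}

\subsection{The pure pinning model}\label{sec:pure}
Let $\tau$ be a renewal process started at $0$, whose increments have a law $K$ on $\{1,2,\dots\}$. Put $p(n)=P(n\in\tau)$. For $t\ge0$ and $\delta\in\mathbb R$ let
\[
Z_n(\delta)=E\Big(\exp\Big(\sum_{i=1}^n(t\zeta_i-\lambda(t)+\delta)\ind_{\{i\in\tau\}}\Big)\ind_{\{n\in\tau\}}\Big),\qquad
F(\delta)=\lim_{n\to\infty}\frac1n\log Z_n(\delta).
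\]
For the laws $K$ considered here, $F$ is an almost sure, non-random limit. There is $\delta_c=\delta_c(K,t)\in[0,\infty)$ such that $F(\delta)=0$ for $\delta\le\delta_c$ and $F(\delta)>0$ for $\delta>\delta_c$ (see \cite{G}). The annealed critical point is $0$, so $\delta_c$ is the gap. When $t>0$ and $\sum_np(n)^2=\infty$, we define
\begin{equation}\label{defN}
N=N(K,t)=\min\Big\{m:\ \sigma^2(t)\sum_{n=1}^mp(n)^2\ge1\Big\}.
\end{equation}

\begin{theorem}\label{th:ren}
Assume that $n^{3/2}K(n)$ is positive and slowly varying.
\begin{itemize}
\item[(i)] For all $t$ and $\delta$, $F(\delta)=0$ if and only if $\E[Z_n(\delta)^{2/3}]\le1$ for every $n$.
\item[(ii)] If $\sum_np(n)^2=\infty$, then, with the constant $\cc$ of Theorem~\ref{th:main},
\[
\lim_{t\downarrow0}\ Np(N)\,\delta_c(K,t)=\cc .
\]
\end{itemize}
\end{theorem}

If $\sum_np(n)^2<\infty$, then $\delta_c=0$ for small $t$ \cite{Al,T1,BL}. So (ii) covers all the cases of exponent $3/2$ in which weak disorder creates a gap. Let now $u_c(s)$ be the critical value of $u$ for the simple random walk with hamiltonian $\sum_i(-u+s\zeta_i)\ind_{\{S_i=0\}}$. The next statement sharpens both \eqref{BL} and the bound $u_c(s)\ge cs^2$ of \cite{Pet}.

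\begin{corollary}\label{cor}
As $s\downarrow0$,
\[
u_c(s)=\lambda(s)-\big(4\sqrt\pi\,e^{(\gamma_E-\pi)/2}\,\cc+o(1)\big)\exp\Big(-\frac{\pi}{2\sigma^2(s)}\Big).
\]
\end{corollary}

\section{Proof of the theorems and of the corollary}

Let $K_0(n)$ be the probability that $S$ first returns to $0$ at time $2n$, and put
\[
K_h(n)=K_0(n)\,\frac{1+e^{-4hn}}{2-r_h},\qquad h\in[0,\infty].
\]
This is a probability, because $\sum_nK_0(n)z^n=1-\sqrt{1-z}$. Its renewal function has the generating function \eqref{ph}. Summing over the signs of the excursions and relabelling $\zeta_{2i}$ as $\zeta_i$, we get
\begin{equation}\label{reduction}
Z^{\rm pin}_{2n}=Z_n(\delta)\qquad\text{with}\quad K=K_h,\quad t=\beta s,\quad\delta=\beta_a+\log(1-r_h/2).
\end{equation}
In Theorem~\ref{th:main} the relevant value of $h$ varies with $t$. We therefore work with sequences of models $(K_\nu,t_\nu)_{\nu\ge1}$, the law of $\zeta_1$ being fixed along each sequence. The index $\nu$ is usually omitted.

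\begin{definition}
A sequence of models is \emph{regular} if there are a constant $C_0$ and a non-increasing function $\rho:(0,\infty)\to(0,1]$, regularly varying of index $-1/2$, such that
\[
C_0^{-1}\le p(n)/\rho(n)\le C_0,\qquad C_0^{-1}\le n^2\rho(n)K(n)\le C_0\qquad\text{for all }n,\nu\ge1 .
\]
It is \emph{admissible} if moreover $\sum_n\rho(n)^2=\infty$, $0<t_\nu\to0$, and, with $N=N(K_\nu,t_\nu)\to\infty$,
\begin{equation}\label{adm}
p(\lceil xN\rceil)/p(N)\to x^{-1/2}\quad\text{locally uniformly in }x\in(0,\infty).
\end{equation}
\end{definition}

For a fixed $K$ as in Theorem~\ref{th:ren}, we have $p(n)\sim1/(2\pi n^2K(n))$ by \cite[Theorem B]{Don}. Every sequence $(K,t_\nu)$ is then regular, with $\rho(x)=\sup_{n\ge x}p(n)$. It is admissible if $\sum p(n)^2=\infty$ and $0<t_\nu\to0$.

The letters $c,C$ denote positive constants that do not depend on $\nu$. They may depend on $\rho$, $C_0$, the law of $\zeta_1$, and the exponents $\kappa,\gamma$ in use. Potter's bounds and Karamata's theorem \cite[Section 1.5]{BGT} give, for $\kappa>0$ and $1\le m\le n$,
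\begin{gather}
c(n/m)^{1/2-\kappa}\le\rho(m)/\rho(n)\le C(n/m)^{1/2+\kappa},\label{potter}\\
\sum_{i=0}^np(i)\asymp np(n),\qquad \bar K(n):=\sum_{i\ge n}K(i)\asymp\frac1{np(n)},\qquad\sum_{i<n}iK(i)\le Cn\bar K(n).\label{kara}
\end{gather}
Here $\asymp$ means that the ratio lies between $c$ and $C$.

Put $\xi_n=e^{t\zeta_n-\lambda(t)}-1$ and $\sigma^2=\sigma^2(t)=\E\xi_n^2$. The letter $A$ denotes a finite non-empty set $\{n_0<\dots<n_k\}$ of non-negative integers, and the differences $n_i-n_{i-1}$ are its \emph{jumps}. We write
\[
K(A)=\prod_{i=1}^kK(n_i-n_{i-1}),\qquad \xi_A=\prod_{n\in A}\xi_n,\qquad w_\delta(A)=e^{\delta k}K(A)\prod_{n\in A}(1+\xi_n).
\]
Given an integer $\ell\ge1$, the \emph{blocks} are $B_j=\{j\ell,\dots,(j+1)\ell-1\}$. Our basic quantity is
\[
W_j=W_j(\ell,\delta)=\frac1{\ell^2p(\ell)}\sum_{A:\ \min A\in B_0,\ \max A\in B_j}w_\delta(A),\qquad j\ge0 .
\]
A jump is \emph{long} if it is at least $\ell$, and \emph{short} otherwise. A long jump from $x\in B_i$ to $y\in B_{i'}$ satisfies $i'>i$ and $y-x\asymp(i'-i)\ell$. Hence, by \eqref{potter},
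\begin{equation}\label{jump}
c(i'-i)^{-3/2-\kappa}\le\ell^2p(\ell)K(y-x)\le C(i'-i)^{-3/2+\kappa}.
\end{equation}

\subsection{\textit{Proof of Theorems \ref{th:moment} and \ref{th:ren}(i)}}\label{sec:crit}
We consider a regular sequence. Delocalization bounds the moments of order less than $2/3$ (Step 1). In the other direction, delocalization follows from estimates on a moment of order greater than $2/3$ (Step 2). An interpolation in $\delta$ joins the two (Step 3). The estimates are uniform in $\ell$, which will allow us to use them in the weak disorder limit.

\subsubsection*{STEP 1: rare stretches}
The first lemma applies the strategy of \cite{BG,GT} to blocks.

\begin{lemma}\label{lem:rare}
Let $0<\gamma<2/3$. If $F(\delta)=0$, then $\E[W_j(\ell,\delta)^\gamma]\le C(j+2)$ for all $\ell\ge1$ and $j\ge0$, with $C$ independent of $\delta$, $\ell$ and $j$.
\end{lemma}

\begin{proof}
Since $F(0)=0$ and $W_j$ is non-decreasing in $\delta$, we may assume $\delta\ge0$. Take $z>0$ with $q:=\PP(W_j>z)>0$. Call $m\ge1$ good if the translate of $W_j$ by $m(j+2)\ell$ exceeds $z$. These events are independent and have probability $q$. Let $m_1<m_2<\cdots$ be the good integers, and put $m_0=0$ and $x_n=(m_n+1)(j+2)\ell$.

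In $Z_{x_n}$, keep only the configurations $\{0\}\cup A_1\cup\dots\cup A_n\cup\{x_n\}$ in which $A_i$ starts in $B_{m_i(j+2)}$ and ends in $B_{m_i(j+2)+j}$. The connecting jumps are long, and the last one is at most $2\ell$. By \eqref{jump},
\[
Z_{x_n}(\delta)\ge(1+\xi_{x_n})\min_{i\le2\ell}K(i)\ \prod_{i=1}^n\frac{cz}{\big((j+2)(m_i-m_{i-1})\big)^{3/2+\kappa}} .
\]
Almost surely, $x_n/n$ has a finite limit, $\log(1+\xi_x)=o(x)$, and $\frac1n\sum_{i\le n}\log(m_i-m_{i-1})$ tends to $\E\log m_1\le\log(1/q)$. Thus $F(\delta)=0$ forces $cz\le((j+2)/q)^{3/2+\kappa}$, that is,
\[
\PP(W_j>z)\le C(j+2)z^{-1/(3/2+\kappa)} .
\]
Choose $\kappa$ with $\gamma(3/2+\kappa)<1$ and integrate over $z\ge1$.
\end{proof}

\subsubsection*{STEP 2: cutting at long jumps}
We use the fractional moment method of \cite{T2,DGLT,GLT1} in the following form. Let $W_{j,k}$ be the contribution to $W_j$ of the sets with exactly $k$ long jumps. For $\gamma\in(2/3,1)$ put
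\[
a_k=a_k(\ell,\delta)=\sum_{j\ge0}\E\big[W_{j,k}^\gamma\big].
\]

\begin{lemma}\label{lem:cut}
There are $C_1,\omega>0$, depending only on $\rho$, $C_0$, $\gamma$ and an upper bound for $\delta$, with the following properties.
\begin{itemize}
\item[(a)] $a_{k+k'+1}\le C_1a_ka_{k'}$ for all $k,k'\ge0$.
\item[(b)] Let $D\ge1$. If in $a_{k+k'+1}$ we keep only the sets whose $(k+1)$-th long jump is at least $D\ell$, the result is at most $C_1D^{-\omega}a_ka_{k'}$.
\item[(c)] If $a_0<\infty$ and $C_1a_k<1$ for some $k$, then $F(\delta)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $\kappa$ with $\omega:=\gamma(3/2-\kappa)-1>0$. Cutting at the $(k+1)$-th long jump and using \eqref{jump}, we get
\[
W_{j,k+k'+1}\le C\sum_{0\le i<i'\le j}W_{i,k}\,(i'-i)^{-3/2+\kappa}\,W^{(i')}_{j-i',k'},
\]
where the superscript denotes translation by $i'\ell$. The two random factors depend on disjoint sets of blocks. So (a) follows from $(\sum x_i)^\gamma\le\sum x_i^\gamma$. In (b) only the terms with $i'-i\ge D/2$ occur, which gives the factor $D^{-\omega}$.

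Under the assumptions of (c), part (a) yields $\sum_ka_k<\infty$, hence $\sum_j\E[W_j^\gamma]<\infty$. Then $(W_j)_j$ is almost surely bounded. So is $(Z_n)_n$, because $(1+\xi_0)Z_n\le\ell^2p(\ell)W_{\lfloor n/\ell\rfloor}$.
\end{proof}

We also need some annealed bounds. Write $\bar K=\bar K(\ell)$. By \eqref{kara}, $\sum_{n<\ell}K(n)e^{\alpha n/\ell}\le1-\bar K+C\alpha\bar K$ for $\alpha\in(0,1)$. We fix $\alpha\in(0,\log2)$, depending only on $\rho$ and $C_0$, so small that
\[
\sum_{n<\ell}K(n)e^{\delta+\alpha n/\ell}\le1-\bar K/2\qquad\text{whenever }\delta\le\alpha\bar K .
\]
Let $\|A\|$ be the sum of the short jumps of $A$. A set with $k$ long jumps has $k+1$ runs of short jumps, possibly empty. Summing a geometric series for each run, we obtain for $\delta\le\alpha\bar K$
\begin{equation}\label{ann1}
\frac1{\ell^2p(\ell)}\sum_{\substack{\min A\in B_0\\ k\text{ long jumps}}}e^{\alpha\|A\|/\ell}\,\E w_\delta(A)\le\frac{(2/\bar K)^{k+1}(2\bar K)^k}{\ell p(\ell)}\le C4^k .
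\end{equation}
In particular,
\begin{equation}\label{ann0}
\E W_{j,0}(\ell,\delta)\le Ce^{-\alpha j}\quad\text{and}\quad a_0(\ell,\delta)\le C\qquad\text{for }\delta\le\alpha\bar K .
\end{equation}
The same decomposition at $\delta=-3\bar K$ gives
\begin{equation}\label{ann2}
\E W_{j,k}(\ell,-3\bar K)\le\frac{(e^{-3\bar K}\bar K)^k}{\ell p(\ell)(1-e^{-3\bar K})^{k+1}}\le Ce^{-k}.
\end{equation}
None of these constants depends on $\ell$, $j$ or $k$.

\subsubsection*{STEP 3: interpolation}
The next proposition is a converse of Lemma~\ref{lem:rare}. Its hypothesis concerns each fixed $j$ as $\nu\to\infty$, so it can be checked on a scaling limit.

\begin{proposition}\label{prop:conv}
Let $\ell=\ell_\nu$ and $\delta=\delta_\nu$. Assume either that $\delta\le\alpha\bar K(\ell)$ for large $\nu$, or that $\ell=1$ and $\delta$ is constant. Assume also that
\begin{equation}\label{hyp}
\sup_{j\ge0}\ \frac1{j+2}\limsup_{\nu\to\infty}\E\big[W_j(\ell,\delta)^{\gamma_0}\big]<\infty\qquad\text{for every }\gamma_0\in(0,2/3).
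\end{equation}
Let $\vartheta\in(0,1)$ and $\delta'=(1-\vartheta)\delta-3\vartheta\bar K(\ell)$. Then $F(\delta')=0$ for large $\nu$.
\end{proposition}

\begin{proof}
Here constants may depend on $\vartheta$ and on the suprema in \eqref{hyp}. Take $\gamma>2/3$ so close to $2/3$ that
\[
\gamma_0:=\frac{\gamma(1-\vartheta)}{1-\gamma\vartheta}<\frac23 .
\]
H\"older's inequality for the sum over $A$ gives $W_{j,k}(\ell,\delta')\le W_j(\ell,\delta)^{1-\vartheta}W_{j,k}(\ell,-3\bar K)^\vartheta$. H\"older's inequality for $\E$, together with \eqref{ann2}, then gives
\begin{equation}\label{interp}
\E\big[W_{j,k}(\ell,\delta')^\gamma\big]\le\E\big[W_j(\ell,\delta)^{\gamma_0}\big]^{1-\gamma\vartheta}\,(Ce^{-k})^{\gamma\vartheta}.
\end{equation}
Let $\bar a_k=\limsup_\nu a_k(\ell,\delta')$. We have $\bar a_0<\infty$: use \eqref{ann0} in the first case, and the fact that $W_{j,0}=0$ for $j\ge1$ when $\ell=1$. By Lemma~\ref{lem:cut}(a), all the $\bar a_k$ are finite and $\varrho:=\limsup_k\bar a_k^{1/k}<\infty$.

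Fix $k$, and put $D=e^{\gamma\vartheta k/4}$ and $J=2(k+1)D$. We split the sets contributing to $a_k(\ell,\delta')$ into three classes.
\begin{itemize}
\item Sets ending in $B_j$ with $j\le J$. By \eqref{hyp} and \eqref{interp}, they contribute at most $CJ^2e^{-\gamma\vartheta k}\le Ce^{-ck}$ to $\bar a_k$.
\item Sets with $j>J$ that have a jump of length at least $D\ell$. By Lemma~\ref{lem:cut}(b), they contribute at most $C_1D^{-\omega}\sum_{i<k}\bar a_i\bar a_{k-1-i}$.
\item The remaining sets. They satisfy $\|A\|\ge(j-1-kD)\ell\ge j\ell/2$, so there are none if $\ell=1$. In the first case of the proposition, Jensen's inequality and \eqref{ann1} bound their contribution by $\sum_{j>J}(C4^ke^{-\alpha j/2})^\gamma\le Ce^{-k}$.
\end{itemize}
Altogether,
\[
\bar a_k\le Ce^{-ck}\Big(1+\sum_{i=0}^{k-1}\bar a_i\bar a_{k-1-i}\Big).
\]
This implies $\varrho\le e^{-c}\max(1,\varrho)$, so $\varrho<1$. Hence $C_1\bar a_k<1$ for some $k$, and Lemma~\ref{lem:cut}(c) applies for large $\nu$.
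\end{proof}

\subsubsection*{STEP 4: conclusion}
Take a constant sequence of models and $\ell=1$, so that $W_n=(1+\xi_0)Z_n/p(1)$, with $\xi_0$ independent of $Z_n$.

Suppose that $F(\delta)=0$ and let $\gamma<2/3$. Forcing a renewal at each multiple of $n$ and using Lemma~\ref{lem:rare}, we get $\E[Z_n^\gamma]^m\le\E[Z_{mn}^\gamma]\le C(mn+2)$ for all $m$. So $\E[Z_n^\gamma]\le1$, and we let $\gamma\uparrow2/3$.

Conversely, if $\E[Z_n^{2/3}]\le1$ for all $n$, then \eqref{hyp} holds. Proposition~\ref{prop:conv} gives $(1-\vartheta)\delta-3\vartheta\le\delta_c$ for every $\vartheta\in(0,1)$, so $\delta\le\delta_c$. This proves Theorem~\ref{th:ren}(i), and Theorem~\ref{th:moment} follows by \eqref{reduction}.\qed

\subsection{\textit{Proof of Theorems \ref{th:main} and \ref{th:ren}(ii)}}
Steps 1 to 6 prove the following statement, which contains Theorem~\ref{th:ren}(ii).

\begin{proposition}\label{prop:main}
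There is a constant $\cc$ satisfying \eqref{cbound} such that $Np(N)\delta_c\to\cc$ along every admissible sequence, for every law of $\zeta_1$.
\end{proposition}

In Steps 1 to 3 we fix an admissible sequence, a number $b\ge0$ and an integer $T\ge1$. Constants may depend on $b$ and $T$, and estimates are stated for large $\nu$. We set
\[
\delta=\frac b{Np(N)},\qquad v(n)=\E Z_n(\delta),\qquad v(0)=1,
\]
and we let $v(A)$ be the product of $v$ over the jumps of $A$. Appendix~\ref{app:v} shows that
\begin{gather}
0\le v(n)-p(n)\le C\rho(n)(n/N)^{1/4}\qquad\text{for }1\le n\le TN,\label{v1}\\
\frac{v(\lceil xN\rceil)}{p(N)}\to g(x):=\sum_{k\ge0}\frac{b^k\pi^{(k+1)/2}x^{(k-1)/2}}{\Gamma((k+1)/2)}\quad\text{locally uniformly in }x>0.\label{v2}
\end{gather}
On $(0,T]$ we have $x^{-1/2}\le g(x)\le x^{-1/2}+C$ and $|g'(x)|\le Cx^{-3/2}$. The function $\Lambda(x)=x\rho(x)^2$ is slowly varying.

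\subsubsection*{STEP 1: second moment}
For $r\ge0$, let $G(r)$ be the sum of $v(A)^2\sigma^{2|A|}$ over the sets with $\min A=0$, $\max A=r$ and no jump larger than $TN$. For $z>0$ put
\[
G_z(r)=G(r)e^{-zr/N},\qquad \Sigma_z(D)=\sigma^{-2}-\sum_{1\le n\le\min(D,TN)}v(n)^2e^{-zn/N}.
\]
If $\Sigma_z(D)>0$, a geometric series gives $\sum_{r\le D}G_z(r)\le1/\Sigma_z(D)$, with equality for $D=\infty$.

By \eqref{defN}, $\sigma^{-2}$ differs from $\sum_{n=1}^Np(n)^2$ by at most $p(N)^2$. By \eqref{v1} and \eqref{potter}, for fixed $z$ and $n\le N$, the quantity $|p(n)^2-v(n)^2e^{-zn/N}|/p(N)^2$ is $O((n/N)^{-7/8})$. Dominated convergence therefore gives
\begin{equation}\label{chi}
\frac{\Sigma_z(\infty)}{Np(N)^2}\to\chi(z):=\int_0^T\Big(\frac{\ind_{\{x\le1\}}}x-g(x)^2e^{-zx}\Big)dx .
\end{equation}
The function $\chi$ increases to $+\infty$. Let $\mu_\nu$ be the measure with mass $Np(N)^2G(r)$ at each point $r/N$. Its Laplace transform tends to $1/\chi$ on the half line $\{\chi>0\}$. By the continuity theorem \cite[XIII.1]{Fel}, $\mu_\nu$ converges vaguely on $[0,\infty)$ to the measure $\mu$ with this Laplace transform. In particular, $\mu$ depends only on $b$ and $T$.

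\begin{lemma}\label{lem:small}
For every $\eta>0$ there is $z\ge1$ such that, for large $\nu$,
\[
\Lambda(D)\sum_{r\le D}G_z(r)\le\eta\qquad\text{for all integers }1\le D\le4TN .
\]
In particular, $\bar G:=\sum_{r\le TN}G(r)\le C/\Lambda(N)$.
\end{lemma}

\begin{proof}
Choose $z\ge1$ with $\chi(z)\ge4C_0^2/\eta$. By \eqref{chi} and $v\ge p$, for large $\nu$,
\[
\Sigma_z(D)\ge\frac{2\Lambda(N)}\eta+\frac1{eC_0^2}\sum_{D<n\le N/z}\rho(n)^2 .
\]
There is $H$ such that $\sum_{D<n\le HD}\rho(n)^2\ge eC_0^2\Lambda(D)/\eta$ for all integers $D\ge1$. Indeed, this sum is equivalent to $\Lambda(D)\log H$ as $D\to\infty$. The finitely many remaining values of $D$ are handled by increasing $H$, since $\sum\rho(n)^2=\infty$.

If $D\le N/(zH)$, the second term of the display is therefore at least $\Lambda(D)/\eta$. If $N/(zH)<D\le4TN$, so is the first, because $\Lambda(D)/\Lambda(N)\to1$ uniformly in this range.
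\end{proof}

\subsubsection*{STEP 2: fourth moment}
We decompose into stretches, as in the moment computations for directed polymers \cite{CSZm,CZ}.

\begin{lemma}\label{lem:four}
Let $\kappa\in(0,1/4)$, and let $I\subset[0,TN)$ be an interval of $M\ge1$ integers. Let $f(A)$, for $A\subset[0,TN)$, be real numbers with $|f(A)|\le v(A)\ind_{\{\min A\in I\}}$. Then, uniformly in $I$ and $f$,
\[
\Big\|p(N)\sum_Af(A)\xi_A\Big\|_4\le C(M/N)^{1/2-\kappa}.
\]
By symmetry, the same holds with $\max A$ in place of $\min A$.
\end{lemma}

\begin{proof}
Expand $\E[(\rho(M)\sum_Af(A)\xi_A)^4]$ as a sum over $A_1,\dots,A_4$. Give each $n\in\bigcup A_i$ the label $\{i:n\in A_i\}$. Only the configurations whose labels all have at least two elements contribute. For large $\nu$ we have $|\E\xi_n^3|\le\sigma^2$ and $\E\xi_n^4\le\sigma^2$, so each point contributes a factor at most $\sigma^2$.

Split $\bigcup A_i$ into \emph{stretches}. A stretch is either a maximal run of successive points with the same label of size two, or a single point with a larger label. Let the stretches be $[x_k,y_k]$, $1\le k\le m$, in increasing order, with labels $J_k$. Put $r_k=y_k-x_k$, $d_1=M$, and $d_k=x_k-y_{k-1}$ for $k\ge2$. The factors internal to stretch $k$, summed over its interior points, are at most $G(r_k)$.

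There remains one \emph{entry factor} for each $k$ and each $i\in J_k$. It equals $\rho(M)$ if $x_k=\min A_i$. Otherwise it is the value of $v$ at the jump of $A_i$ that ends at $x_k$. We claim that each entry factor is at most $C\rho(d_k)$, and that it is at most $C\rho(d_{k-1}+r_{k-1}+d_k)$ if $k\ge2$ and $i\notin J_{k-1}$. For a jump, this follows from $v\le C\rho$ and the monotonicity of $\rho$. If $x_k=\min A_i$ and $k\ge2$, then $x_1,x_k\in I$, so $d_k\le M$ and $d_{k-1}+r_{k-1}+d_k\le2M$. The claim follows.

If $k\ge2$ and $J_k\not\subset J_{k-1}$, two entry factors of stretch $k$ thus have product at most
\[
C\rho(d_k)\rho(d_{k-1}+r_{k-1}+d_k).
\]
If $J_k\subset J_{k-1}$, then $|J_{k-1}|\ge3$ and $r_{k-1}=0$. In this case we also use a third entry factor of stretch $k-1$. Since $\rho(d_{k-1})\rho(d_k)\le C\rho(d_{k-1}+d_k)$, we get the same bound. The unused factors are bounded, so the product of all entry factors is at most
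\[
C^m\rho(M)^2\prod_{k=2}^m\rho(d_k)\rho(d_{k-1}+r_{k-1}+d_k).
\]

Take $\eta$ and $z$ as in Lemma~\ref{lem:small}. Karamata's theorem gives $\sum_{n\ge1}\rho(n)\rho(D+n)n^{-\kappa}\le C\Lambda(D)D^{-\kappa}$ for $D\ge1$. Hence, for $1\le d\le TN$,
\begin{equation}\label{schur}
\sum_{r\le TN}G_z(r)\sum_{n\ge1}\rho(n)\rho(d+r+n)n^{-\kappa}\le C\sum_{r\le TN}G_z(r)\frac{\Lambda(d+r)}{(d+r)^{\kappa}}\le C\eta\,d^{-\kappa}.
\end{equation}
For the last inequality, group the terms with $2^id\le d+r<2^{i+1}d$ and apply Lemma~\ref{lem:small} with $D=2^{i+1}d$. The constants so far do not depend on $\eta$ or $z$.

Multiply each term of the expansion by $(TN/d_m)^\kappa e^{zT}\prod_ke^{-zr_k/N}$, which is at least $1$. The sum over $r_m$ is at most $\eta/\Lambda(TN)$. Then sum over $(r_{k-1},d_k)$ for $k=m,\dots,2$, using \eqref{schur}. There are $M$ choices for $x_1$ and at most $11^m$ for the labels. We find
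\[
\E\Big[\Big(\rho(M)\sum_Af(A)\xi_A\Big)^4\Big]\le e^{zT}\Big(\frac{TN}M\Big)^\kappa\frac{\Lambda(M)}{\Lambda(TN)}\sum_{m\ge1}(C\eta)^m .
\]
Fix $\eta$ with $C\eta\le1/2$. By \eqref{potter}, the right side is at most $C(N/M)^{2\kappa}$, and $p(N)/\rho(M)\le C(M/N)^{(1-\kappa)/2}$. This proves the lemma.
\end{proof}

\subsubsection*{STEP 3: a universal scaling limit}
We combine coarse graining with Lindeberg's method, an idea of \cite{CSZ}. For $b=0$ and a fixed random walk, a scaling limit of this type is the main result of \cite{WY}. We need $b>0$ and varying renewal laws, so we give a full proof.

\begin{proposition}\label{prop:univ}
Fix $\theta>0$, $b\ge0$ and $j\ge0$. Then $W_j\big(\lceil\theta N\rceil,b/(Np(N))\big)$ is bounded in $L^4$ and converges in law to a variable $\mathbf W_j(\theta,b)$. The limit law is the same for all admissible sequences and all laws of $\zeta_1$.
\end{proposition}

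\begin{proof}
Let $\ell=\lceil\theta N\rceil$ and take $T>(j+1)\theta$. For functions $\phi,\psi$ on $[0,T]$ put
\[
Q(\phi,\psi)=p(N)\sum_{A\subset[0,TN)}\phi(\min A/N)\,v(A)\,\psi(\max A/N)\,\xi_A .
\]
By Lemma~\ref{lem:four}, $\|Q(\phi,\psi)\|_4\le C\|\phi\|_\infty\|\psi\|_\infty$. Extend $v$ and $g$ by zero to negative arguments. Expanding the products $\prod(1+\xi_n)$ gives
\[
W_j=\frac1{\ell^2p(\ell)}\sum_{x\in B_0,\,y\in B_j}v(y-x)+\frac{N^2p(N)}{\ell^2p(\ell)}\,Q(\phi_\nu,\psi_\nu),
\]
where
\[
\phi_\nu(n/N)=\frac1{Np(N)}\sum_{x\in B_0}v(n-x),\qquad\psi_\nu(n/N)=\frac1{Np(N)}\sum_{y\in B_j}v(y-n).
\]
We now use \eqref{adm}, \eqref{v2} and the bound $v(n)\le Cp(N)(n/N)^{-3/4}$. The first term of $W_j$ converges to a number depending only on $(\theta,b,j)$, and the factor in front of $Q$ tends to $\theta^{-3/2}$. The functions $\phi_\nu$ and $\psi_\nu$ converge uniformly on the grid to the continuous functions $\int_0^\theta g(\cdot-x)dx$ and $\int_{j\theta}^{(j+1)\theta}g(y-\cdot)dy$. By uniform approximation, it suffices to treat $Q=Q(\phi,\psi)$ for fixed $\phi,\psi\in C^1([0,T])$.

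Take a second admissible sequence, whose quantities carry a prime. Its disorder is independent of the first and may have another law. We shall prove that
\begin{equation}\label{compare}
\E\Theta(Q)-\E\Theta(Q')\to0
\end{equation}
for every bounded $\Theta$ with three bounded derivatives. The variables $Q$ are tight, and subsequences of admissible sequences are admissible. So \eqref{compare} shows that all subsequential limits coincide, which proves the proposition. Below, constants may depend on $\phi,\psi,\Theta$, but not on the parameter $\eps$.

\smallskip\emph{Coarse graining.}
Let $\kappa=1/100$, let $1/\eps$ be a large integer, and put $\bar\eps=\eps^{1+2\kappa}$. Consider the intervals $I_i=[(i-1)\eps,i\eps-\bar\eps]$, $1\le i\le T/\eps$. The integers of $[0,TN)$ outside $\bigcup NI_i$ form $T/\eps$ corridors, each with at most $2\bar\eps N$ points.

Suppose that $A$ first meets a given corridor at the $k$-th point of that corridor. The preceding point of $A$, if there is one, is at distance at least $k$. The $\xi_A$ are orthogonal, so the sets meeting this corridor contribute to $\E Q^2$ at most
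\[
Cp(N)^2\bar G\sum_{k\le2\bar\eps N}\Big(1+\bar G\sum_{k\le n\le TN}v(n)^2\Big)\le\frac CN\sum_{k\le2\bar\eps N}(N/k)^\kappa\le C\bar\eps^{\,1-\kappa}.
\]
Here we used Lemma~\ref{lem:small} and \eqref{potter}. Discarding all the sets that meet a corridor thus changes $Q$ by a variable with second moment at most $C\eps^{\kappa-2\kappa^2}$.

In a remaining set, replace $v(n)$ by $p(N)g(n/N)$ for each jump between two different intervals $NI_i$, and call the new product $\tilde v(A)$. There are at most $T/\eps$ such jumps, and they lie in $[\bar\eps N,TN]$. By \eqref{v2}, $\tilde v(A)/v(A)\to1$ uniformly in $A$ for fixed $\eps$. The resulting $L^2$ error tends to $0$. After these two changes $Q$ becomes
\[
\mathcal P(X)=\sum_{k\ge1}\ \sum_{i_1<\dots<i_k}\int\phi(x_1)\prod_{l=2}^kg(x_l-y_{l-1})\ \psi(y_k)\prod_{l=1}^kX_{i_l}(dx_l,dy_l),
\]
where the $X_i$ are the independent centered signed measures on $I_i^2$ defined by
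\[
X_i(f)=p(N)\sum_{A\subset NI_i}f(\min A/N,\max A/N)\,v(A)\,\xi_A .
\]
The functional $\mathcal P$ is the same for the two sequences.

By orthogonality, $\E[X_i(f)^2]=m_i(f^2)$, where $m_i$ has mass $p(N)^2G(y-x)$ at each grid point $(x/N,y/N)\in I_i^2$ with $x\le y$. By Step 1, for continuous $f$,
\[
m_i(f)\to\int\mu(dr)\int f(x,x+r)\ind_{\{x,\,x+r\in I_i\}}\,dx .
\]
The measures $m_i'$ have the same limit.

\smallskip\emph{Replacement of one interval.}
We replace $X_i$ by $X_i'$, one index at a time. For a signed measure $Y$ on $I_i^2$,
\[
\mathcal P(X_1,\dots,X_{i-1},Y,X'_{i+1},\dots)=\mathcal P_i+Y(L\otimes R),
\]
where $(\mathcal P_i,L,R)$ is independent of $(X_i,X_i')$. Here, for $x\in I_i$,
\[
L(x)=\phi(x)+p(N)\sum_{A\subset NI_1\cup\dots\cup NI_{i-1}}\phi(\min A/N)\,\tilde v(A)\,g(x-\max A/N)\,\xi_A .
\]
The function $R$ is the mirror expression, built from $\psi$ and the primed model. In particular, $L$ and $R$ are independent.

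Split the sum according to $x-\max A/N\in[D,2D)$, with $D=\bar\eps,2\bar\eps,4\bar\eps,\dots$. By Lemma~\ref{lem:four}, each piece has $L^4$ norm at most $CD^{-\kappa}$. If $g$ is replaced by its derivative, the bound becomes $CD^{-1-\kappa}$. Hence $\|L(x)\|_4\le C\bar\eps^{\,-\kappa}$ and $\|\partial_xL(x)\|_4\le C\bar\eps^{\,-1-\kappa}$ on $I_i$. Introduce the norm
\[
\|f\|_*^4=\frac1{|I_i|}\int_{I_i}\big(f^4+\eps^4(\partial_xf)^4\big)dx .
\]
Since $\eps\bar\eps^{\,-1-\kappa}\le\eps^{-4\kappa}$, we have $\E\|L\|_*^4\le C\eps^{-16\kappa}$, and likewise for $R$. Moreover $\|f\|_\infty\le2\|f\|_*$. Applying Lemma~\ref{lem:four} conditionally on $L$ and $R$, we get
\[
\|X_i(L\otimes R)\|_4+\|X_i'(L\otimes R)\|_4\le C\eps^{1/2-9\kappa}.
\]
The unit ball of $\|\cdot\|_*$ is relatively compact in $C(I_i)$. As $m_i$ and $m_i'$ have the same weak limit,
\[
|(m_i-m_i')(L^2\otimes R^2)|\le o(1)\,\|L\|_*^2\|R\|_*^2,
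\]
where $o(1)$ is deterministic and tends to $0$ as $\nu\to\infty$ for fixed $\eps$.

Expand $\Theta$ to second order around $\mathcal P_i$. The first order terms have mean zero. The last two displays control the remainders and the second order terms, and give
\[
\limsup_\nu\big|\E\Theta\big(\mathcal P_i+X_i(L\otimes R)\big)-\E\Theta\big(\mathcal P_i+X_i'(L\otimes R)\big)\big|\le C\eps^{3/2-27\kappa}.
\]
Summing over $i$ and adding the coarse graining errors, we obtain
\[
\limsup_\nu|\E\Theta(Q)-\E\Theta(Q')|\le C\eps^{1/2-27\kappa}+C\eps^{\kappa/2-\kappa^2}.
\]
Letting $\eps\to0$ proves \eqref{compare}.
\end{proof}

\subsubsection*{STEP 4: convergence of the critical point}
Define
\begin{equation}\label{defc}
\cc=\sup\mathcal D,\qquad\mathcal D=\Big\{b\ge0:\ \sup_{j\ge0}\frac{\E[\mathbf W_j(\theta,b)^\gamma]}{j+2}<\infty\ \text{ for all }\theta>0,\ \gamma\in(0,\tfrac23)\Big\}.
\end{equation}
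By Proposition~\ref{prop:univ}, $\cc$ depends neither on the admissible sequence nor on the law of $\zeta_1$. The moments in \eqref{defc} are the limits of the discrete ones.

If $b\ge0$ and $b\le Np(N)\delta_c$ for infinitely many $\nu$, then $b\in\mathcal D$ by Lemma~\ref{lem:rare}. So $0\in\mathcal D$ and $\limsup_\nu Np(N)\delta_c\le\cc$.

Conversely, let $b\in\mathcal D$, $\delta=b/(Np(N))$ and $\ell=\lceil\theta N\rceil$. By \eqref{kara} and \eqref{adm}, for large $\nu$,
\begin{equation}\label{scale}
c\,\theta^{-1/2}\le Np(N)\bar K(\ell)\le C\theta^{-1/2},
\end{equation}
with $c,C$ independent of $\theta$. Fix $\theta$ so small that $\delta\le\alpha\bar K(\ell)$ for large $\nu$. Condition \eqref{hyp} holds because $b\in\mathcal D$. Proposition~\ref{prop:conv} gives
\[
\liminf_\nu Np(N)\delta_c\ge(1-\vartheta)b-3C\vartheta\,\theta^{-1/2}.
\]
Let $\vartheta\downarrow0$ and take the supremum over $b$. We have proved that $Np(N)\delta_c\to\cc$ in $[0,\infty]$.

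\subsubsection*{STEP 5: positivity of $\cc$}
We use a change of measure in the manner of \cite{DGLT,GLT1}. As in \cite{BCT}, the function that detects favorable environments is built from partition functions on a smaller scale. In this step, constants do not depend on the parameters $\theta,V,M,n$ introduced below.

Let $\ell=\lceil\theta N\rceil$, and let $G$ and $\mu$ be those of Step 1 for $b=0$ and $T=1$. Then $\chi(z)=\int_0^1(1-e^{-zx})x^{-1}dx$ is positive for all $z>0$ and tends to $0$ with $z$. So $\mu$ has infinite mass. In the expansion of $W_0(\ell,0)$ from Step 3, keep the sets with $\min A\in[\ell/4,\ell/2]$ and diameter at most $\ell/4$. By orthogonality and \eqref{kara},
\[
\Var W_0(\ell,0)\ge c\,\ell p(\ell)^2\sum_{r\le\ell/4}G(r).
\]
Since $\ell p(\ell)^2\sim Np(N)^2$, Proposition~\ref{prop:univ} gives $\Var\mathbf W_0(\theta,0)\ge c\mu([0,\theta/4))$. This tends to infinity with $\theta$.

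Let $V\ge1$, and let $W^{(i)}$ be the translate of $W_0(\ell,0)$ to the block $B_i$. We can fix $\theta$, and then $M$, such that $Y_i=\min(W^{(i)},M)$ has variance $\varsigma^2\ge V$ for large $\nu$. Fix an integer $n\ge4M^2$ and put
\[
f_i=1-\frac{Y_i-\E Y_i}{\varsigma\sqrt n}\in\Big[\frac12,\frac32\Big].
\]
The $f_i$ are independent, with mean $1$ and variance $1/n$. Hence $\E f_i^{-3}\le1+C/n$. For $A\subset B_i$ define $q_i(A)$ by
\[
\E\Big[f_i\prod_{x\in A}(1+\xi_x)\Big]=1-q_i(A),
\]
and put $q_i(\emptyset)=0$. As $Y_i$ is a non-decreasing function of the $\xi_x$, Harris' inequality shows that $q_i(A)\ge0$. Also $q_i(A)\le1/2$. Since $Y_i$ and $W^{(i)}-Y_i$ are non-decreasing functions of $W^{(i)}$,
\begin{equation}\label{kill1}
\frac1{\ell^2p(\ell)}\sum_{A\subset B_i}K(A)q_i(A)=\frac{\Cov(Y_i,W^{(i)})}{\varsigma\sqrt n}\ge\sqrt{V/n}.
\end{equation}
Let $P_x$ be the law of the renewal started at $x$. For $x\in B_i$ and $A\subset B_{i+3}$, \eqref{kara} and \eqref{jump} give
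\[
P_x(\tau\cap B_{i+3}=A)\ge\sum_{y=x}^{x+\ell-1}p(y-x)K(\min A-y)K(A)\bar K(\ell)\ge\frac{cK(A)}{\ell^2p(\ell)} .
\]
Combined with \eqref{kill1}, this yields
\begin{equation}\label{kill2}
E_x\big[q_{i+3}(\tau\cap B_{i+3})\big]\ge c\sqrt{V/n}\qquad\text{for all }x\in B_i .
\end{equation}

We now pass to blocks of length $n\ell$, keeping the notation $B_i$ for those of length $\ell$. Fix $j$ and put $\widetilde W=W_j(n\ell,0)$ and $f=\prod_{i<(j+1)n}f_i$. Then
\[
\E[f\widetilde W]=\frac1{(n\ell)^2p(n\ell)}\sum_{0\le x<n\ell}E_x\Big[\sum_{\substack{y\in\tau\\ jn\ell\le y<(j+1)n\ell}}\ \prod_i\big(1-q_i(\tau\cap[x,y]\cap B_i)\big)\Big].
\]
Let $x_0=x$. If $x_k\in B_i$, let $x_{k+1}$ be the first point of $\tau$ beyond $B_{i+3}$, and put $\Pi_k=1-q_{i+3}(\tau\cap B_{i+3})$. For $x_k\le y<x_{k+1}$, the product above is at most $\Pi_0\cdots\Pi_{k-1}$. Given the renewal up to $x_k$, the mean number of its points in $[x_k,x_{k+1})$ is at most $\sum_{i\le4\ell}p(i)\le C\ell p(\ell)$. By \eqref{kill2} and the strong Markov property,
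\[
\E[f\widetilde W]\le\frac{C\ell p(\ell)}{n\ell\,p(n\ell)}\sum_{k\ge0}\big(1-c\sqrt{V/n}\big)^k\le\frac{Cp(\ell)}{p(n\ell)\sqrt{nV}} .
\]
The right side tends to $CV^{-1/2}$ by \eqref{adm}. H\"older's inequality now gives
\[
\limsup_\nu\E\big[\widetilde W^{3/4}\big]\le\limsup_\nu\E[f^{-3}]^{1/4}\,\E[f\widetilde W]^{3/4}\le e^{C(j+1)}V^{-3/8}.
\]
Take $\gamma=3/4$. Together with \eqref{ann0}, this bound shows that
\[
\limsup_\nu a_0(n\ell,0)\le\sum_{j\ge0}\min\big(e^{C(j+1)}V^{-3/8},\,Ce^{-3\alpha j/4}\big),
\]
which tends to $0$ as $V\to\infty$. Let $\delta_1=\alpha\bar K(n\ell)\le1$. By the Cauchy--Schwarz inequality and \eqref{ann0},
\[
a_0(n\ell,\delta_1/2)\le a_0(n\ell,0)^{1/2}a_0(n\ell,\delta_1)^{1/2}\le Ca_0(n\ell,0)^{1/2}.
\]
If $V$ is large enough, Lemma~\ref{lem:cut}(c) with $k=0$ gives $\delta_c\ge\delta_1/2$ for large $\nu$. As in \eqref{scale}, we conclude that $\cc\ge c(n\theta)^{-1/2}>0$.

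\subsubsection*{STEP 6: the upper bound on $\cc$}
By Step 4 we may work with $K=K_0$, for which $p(n)=\binom{2n}n4^{-n}$. It is classical (see \cite[Proposition 3.2]{CSZd}) that
\[
\pi\sum_{n=1}^Np(n)^2=\log N+\gamma_E+4\log2-\pi+o(1).
\]
By \eqref{defN}, as $t\downarrow0$,
\begin{equation}\label{srw}
\frac1{Np(N)}\sim\sqrt{\pi/N}\sim4\sqrt\pi\,e^{(\gamma_E-\pi)/2}\,e^{-\pi/(2\sigma^2)} .
\end{equation}
For $\delta>0$ put $\mathcal R(\delta)=\sum_{n\ge1}(\E Z_n(-\delta))^2$. We claim that
\begin{equation}\label{L2}
\sigma^2\mathcal R(\delta)<1\quad\Longrightarrow\quad\delta_c\le\delta .
\end{equation}
Indeed, expanding in the $\xi_A$ gives $\sum_{n\ge1}\E[Z_n(-\delta)^2]=(1+\sigma^2)\sum_{k\ge1}\sigma^{2k-2}\mathcal R(\delta)^k<\infty$. For $\eps>0$ we have $Z_n(\eps)^2\le Z_n(\delta+2\eps)Z_n(-\delta)$, and so
\[
\E Z_n(\eps)\le\E\big[Z_n(\delta+2\eps)^{2/3}\big]^{3/4}\,\E\big[Z_n(-\delta)^2\big]^{1/4}.
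\]
The left side grows exponentially in $n$. By Theorem~\ref{th:ren}(i), $F(\delta+2\eps)>0$. This proves \eqref{L2}.

With $\eta=e^\delta-1$, the generating function of $\E Z_n(-\delta)$ is $e^\delta/(\eta+\sqrt{1-z})$. Parseval's identity gives
\[
\pi\big(1+\mathcal R(\delta)\big)=e^{2\delta}\int_0^\pi\frac{dx}{\eta^2+2\eta\sqrt{2\sin(x/2)}\,\cos\frac{\pi-x}4+2\sin(x/2)} .
\]
Let $\delta\downarrow0$. On $[0,\eta]$ the denominator is $(1+O(\eta))(\eta^2+\eta\sqrt{2x}+x)$. With $x=\eta^2y^2$, this part of the integral equals
\[
\int_0^{\eta^{-1/2}}\frac{2y\,dy}{1+\sqrt2\,y+y^2}+o(1)=\log\frac1\eta-\frac\pi2+o(1).
\]
On $[\eta,\pi]$ the denominator is $(1+O(\sqrt\eta))\,2\sin(x/2)$, and the integral is $\log(4/\eta)+o(1)$. Thus $\pi\mathcal R(\delta)=\log(4/\delta^2)-3\pi/2+o(1)$, and \eqref{L2} gives
\[
\delta_c\le\big(2e^{-3\pi/4}+o(1)\big)e^{-\pi/(2\sigma^2)} .
\]
Comparing with \eqref{srw} gives the upper bound in \eqref{cbound}. Proposition~\ref{prop:main} is proved.

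\subsubsection*{STEP 7: conclusion}
To prove Theorem~\ref{th:main}, it suffices to consider an arbitrary sequence of pairs $(\beta,s)$ with $0<t=\beta s\to0$. Fix $b\in\{\cc-\eps,\cc+\eps\}$ and put
\[
\beta'=\beta_a-b\,\mathsf d(h_a,t),\qquad h=h_c^0(\beta').
\]
We have $\beta_a\ge\lambda(t)\ge ct^2$. Since $\mathsf k$ is bounded above (Appendix~\ref{app:h}), we also have $\mathsf d(h_a,t)\le Ce^{-c/t^2}$. So $\beta'>0$ eventually, and $h\in(0,\infty]$ is well defined. From $r_h=2(1-e^{-\min(\beta',\log2)})$ and the same formula for $h_a$, we get
\begin{equation}\label{rr}
\min(r_h,r_{h_a})\ge ct^2,\qquad|r_h-r_{h_a}|\le Ce^{-c/t^2}.
\end{equation}

By \eqref{h1} and $K_0/2\le K_h\le2K_0$, the sequence $(K_h,t)$ is regular with $\rho(x)=\min(1,x^{-1/2})$. In particular $\log N\ge c/t^2$, so $r_h^2N\to\infty$. Then \eqref{h1} shows that the sequence is admissible and that $Np_h(N)\sim(2-r_h)\sqrt{N/\pi}$. By \eqref{h2} and \eqref{defN},
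\[
\log N=\frac\pi{(2-r_h)^2\sigma^2(t)}-\mathsf k(h)+o(1).
\]
Proposition~\ref{prop:main} therefore gives $\delta_c(K_h,t)\sim\cc\,\mathsf d(h,t)$. By \eqref{rr} and \eqref{h3} with $n=\lceil t^{-5}\rceil$, we have $\mathsf d(h,t)\sim\mathsf d(h_a,t)$. Hence
\[
\delta_c(K_h,t)\sim\cc\,\mathsf d(h_a,t).
\]

The parameter $\delta$ of \eqref{reduction} is $\beta_a-\min(\beta',\log2)$. It is at least $b\,\mathsf d(h_a,t)$, with equality if $h<\infty$. Suppose that $b=\cc-\eps$. Then eventually either $h=\infty$ or $\delta<\delta_c$, and in both cases $h_c^s(\beta)\le h$. Suppose that $b=\cc+\eps$. Then eventually $\delta>\delta_c$. As $Z_{2n}^{\rm pin}$ is non-increasing in $h\in[0,\infty]$, this gives $h_c^s(\beta)\ge h$.\qed

\subsection{\textit{Proof of Corollary \ref{cor}}}
The pure pinning model corresponds to $K=K_0$, $t=s$ and $\delta=\lambda(s)-u$. Hence $u_c(s)=\lambda(s)-\delta_c(K_0,s)$. The result follows from Theorem~\ref{th:ren}(ii) and \eqref{srw}.\qed

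\appendix
\section{}

\subsection{Proof of \eqref{v1} and \eqref{v2}}\label{app:v}
Put $\eta=e^\delta-1$. Expanding $\prod_{1\le i<n}(1+\eta\ind_{\{i\in\tau\}})$ gives, for $n\ge1$,
\[
v(n)=e^\delta\sum_{k=0}^{n-1}\eta^kp^{(k)}(n),\qquad p^{(k)}(n)=\sum_{\substack{m_0+\dots+m_k=n\\ m_i\ge1}}\ \prod_{i=0}^kp(m_i).
\]
Let $1\le k<n\le TN$. One of the $m_i$ is at least $n/(k+1)$, and its factor is at most $C(k+1)\rho(n)$. The other $m_i$ have sum at most $n$. Therefore
\[
p^{(k)}(n)\le C(k+1)^2\rho(n)\,e^k\Big(\sum_{m\ge1}p(m)e^{-km/n}\Big)^k .
\]
The inner sum is at most $C(n/k)\rho(n/k)\le Cn\rho(n)k^{-1/4}$. Also $\eta n\rho(n)\le C(n/N)^{1/4}$ by \eqref{potter}. It follows that
\begin{equation}\label{vk}
\eta^kp^{(k)}(n)\le\rho(n)\big(C(n/N)^{1/4}k^{-1/4}\big)^k .
\end{equation}
Summing over $k$ and using $0\le\eta\le CN^{-1/4}$ gives \eqref{v1}.

For fixed $k$, the quantity $N^{-k}p(N)^{-k-1}p^{(k)}(\lceil xN\rceil)$ is a Riemann sum. By \eqref{adm} and the bound $p(m)/p(N)\le C(m/N)^{-3/4}$, it converges locally uniformly to the $(k+1)$-fold convolution of $x^{-1/2}$. This convolution equals $\pi^{(k+1)/2}x^{(k-1)/2}/\Gamma((k+1)/2)$. Since $\eta Np(N)\to b$, and \eqref{vk} controls the large values of $k$, we obtain \eqref{v2}.\qed

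\subsection{The renewal function of $K_h$}\label{app:h}
Let $h,h'\in(0,\infty]$ and $n\ge1$. Recall that $p_\infty(n)=\binom{2n}n4^{-n}=(\pi n)^{-1/2}(1+O(1/n))$. We prove that $\mathsf k(h)$ exists, that $\mathsf k(h)\le\mathsf k(\infty)$, and that, with an absolute constant $C$,
\begin{gather}
\max\Big(\frac14,\,1-\frac1{r_h^2n}\Big)\le\frac{p_h(n)}{(2-r_h)p_\infty(n)}\le1,\label{h1}\\
\Big|\frac\pi{(2-r_h)^2}\sum_{m=1}^np_h(m)^2-\log n-\mathsf k(h)\Big|\le\frac C{r_h^2n},\label{h2}\\
|\mathsf k(h)-\mathsf k(h')|\le Cn^2|r_h-r_{h'}|+\frac C{n\min(r_h,r_{h'})^2}.\label{h3}
\end{gather}

Write $r=r_h$ and $q=e^{-4h}$, and let $D(z)$ be the denominator in \eqref{ph}. It is analytic off $[1,\infty)$. It has no zero there, since it is positive for real $z<1$ and its imaginary part has the sign opposite to that of $\operatorname{Im}z$. Moreover $1/D(z)=O(|1-z|^{-1/2})$ near $1$ and near infinity. Moving the Cauchy contour onto the cut gives
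\[
\frac{p_h(n)}{2-r}=\frac1\pi\int_0^\infty\operatorname{Im}\frac1{D(1+y+i0)}\ \frac{dy}{(1+y)^{n+1}} .
\]
We have $D(1+y+i0)=-i\sqrt y+e(y)$, where $e(y)=\sqrt{r^2-qy}-r$ satisfies $\operatorname{Im}e(y)\le0$ and $|e(y)|\le\sqrt y$. For $y\le r^2$, the number $e(y)$ is real and $|e(y)|\le y/r$. Hence, for all $y>0$,
\[
\max\Big(\frac14,\,1-\frac y{r^2}\Big)\le\sqrt y\,\operatorname{Im}\frac1{D(1+y+i0)}\le1 .
\]
Now \eqref{h1} follows from the Beta integrals
\[
\frac1\pi\int_0^\infty\frac{y^{-1/2}\,dy}{(1+y)^{n+1}}=p_\infty(n),\qquad\frac1\pi\int_0^\infty\frac{y^{1/2}\,dy}{(1+y)^{n+1}}=\frac{p_\infty(n)}{2n-1}.
\]
By \eqref{h1}, $|\pi(2-r)^{-2}p_h(m)^2-1/m|\le C/(r^2m^2)$. This gives the existence of $\mathsf k(h)$ and \eqref{h2}. The upper bound in \eqref{h1} gives $\mathsf k(h)\le\mathsf k(\infty)$.

Finally, the kernel $(2-r_h)K_h$ is pointwise monotone in $h$ and has total mass $2-r_h\ge1$. Hence $\sum_m|K_h(m)-K_{h'}(m)|\le2|r_h-r_{h'}|$. Coupling the first $m$ increments of the two renewals gives $|p_h(m)-p_{h'}(m)|\le2m|r_h-r_{h'}|$. Together with \eqref{h2}, this proves \eqref{h3}.\qed

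\end{document}
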